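# Vorticity destroys small-data global regularity for the two-dimensional Euler–Poisson system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Small, smooth, localized, irrotational perturbations of the constant equilibrium of the electron Euler–Poisson system are globally regular. We prove that in the plane, for every $N$, there are neutral, compactly supported, smooth perturbations with vorticity, arbitrarily small in $H^N$, whose solutions blow up in finite time. The irrotational part of these data generates a global solution by itself.

## 1. Introduction

We study the electron Euler–Poisson system on $\mathbb R^2$, with the normalization and pressure law of Li and Wu [12]:

$$
\partial_tn+\operatorname{div}(nv)=0,\qquad \partial_tv+v\cdot\nabla v+n\nabla n=E,\qquad E=\nabla\Delta^{-1}(n-1). \tag{1}
$$

A *smooth solution* has $n>0$ and $(n-1,v,E)\in C_tH^k$ for all $k$. By the standard theory of symmetric hyperbolic systems [13], smooth data have a unique maximal smooth solution on an interval $[0,T_*)$. If $T_*<\infty$, then $\int_0^{T_*}\|\nabla(n,v)\|_\infty\,dt=\infty$.

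**Previous results.** Guo [5] proved that the electric field prevents shock formation for small irrotational data in $\mathbb R^3$. Li–Wu [12] and Ionescu–Pausader [10] settled the two-dimensional case, and Guo–Han–Zhang [6] the one-dimensional case. Analogues for Euler–Maxwell systems are in [3, 7].

All these theorems concern flows without vorticity. With vorticity of size $\delta_0$, Ionescu–Lie [9] obtained a lifespan $\gtrsim\delta_0^{-1}$ for the three-dimensional one-fluid Euler–Maxwell system; see also Sun [17]. Ionescu and Lie leave global existence with vorticity open for all Euler–Maxwell and Euler–Poisson systems. They single out dimension two, where there is no vortex stretching, as the most promising case for longer existence.

The known blow-up results concern large data [8, 14] or pressureless models [15]. To my knowledge, no singularity was known to form from data small in high Sobolev norms for the electron system with pressure.

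**The new result.** Write $(r,\theta)$ for polar coordinates.

**Theorem 1.** *Let $N\ge1$, $\varepsilon>0$ and $0\le\sigma<\frac12$. There are vector fields $G_0,v^\sharp,v^\flat\in C_c^\infty(\mathbb R^2)$ with $\operatorname{div}v^\flat=0$ and*

$$
\|\langle r\rangle^2G_0\|_{H^{N+1}}+\|\langle r\rangle^2v^\sharp\|_{H^N}+\|\langle r\rangle^\sigma v^\flat\|_{H^N}+\|\operatorname{curl}v^\flat\|_{L^1}\le\varepsilon,
$$

*such that the smooth solution of (1) with $n(0)=1+\operatorname{div}G_0$ and $v(0)=v^\sharp+v^\flat$ has $T_*<\infty$.*

Thus no $H^N$ neighbourhood of the equilibrium consists of global solutions, even among neutral compactly supported perturbations.

The blow-up is caused by the vorticity. If $v(0)$ is replaced by its gradient part, the Li–Wu unknown becomes $|\nabla|^{-1}\operatorname{div}(\langle\nabla\rangle G_0+iv^\sharp)$. For $N$ large and $\varepsilon$ small, the Klein–Gordon dispersive estimate shows that this satisfies the hypothesis of [12, Theorem 1.1], so that solution is global.

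The support of our data grows as $\varepsilon\to0$. The theorem does not decide what happens when the solenoidal part is also small in strongly weighted norms, and it does not describe the singularity.

**Outline.** The proof has five steps.

1. A weak annular vortex of large radius bends sound rays into circles and acts as a waveguide (§2).
2. A tiny travelling wave in the guide creates a sonic horizon, in the sense of Unruh [19], in a rotating frame (§3).
3. The horizon compresses a far smaller pulse exponentially, until it is almost a jump (§4).
4. The true solution follows this picture (§5).
5. The near-jump forces breakdown, in spite of the nonlocal field (§6).

We borrow progressing-wave expansions [11], high-order approximate solutions [4], energy–Casimir functionals [1], microlocal decoupling [18], relative energy [2], and an averaged quantity in the spirit of Sideris [16].

## 2. Notation and the vortex

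### 2.1. Algebra

A *field* is a pair $f=(\rho_f,v_f)$ of a scalar and a vector. We write $u_f,w_f$ for the radial and angular components of $v_f$, and $\omega_f=\operatorname{curl}v_f$, $E_f=\nabla\Delta^{-1}\rho_f$. The norm $\|\cdot\|$ is that of $L^2$. Put

$$
\mathcal Jf=(\operatorname{div}v_f,\nabla\rho_f),\qquad D_g=v_g\cdot\nabla+\rho_g\mathcal J,\qquad B_gf=D_gf+D_fg,
$$

$$
H_gf=(\rho_g\rho_f+v_g\cdot v_f,\ \rho_gv_f+\rho_fv_g),\qquad \gamma(g)=\max(\|\nabla\rho_g\|_\infty,\|\nabla v_g\|_\infty),
$$

where matrices carry the Hilbert–Schmidt norm. With $v^\perp=(-v_2,v_1)$,

$$
B_gf=\mathcal JH_gf+(0,\ \omega_gv_f^\perp+\omega_fv_g^\perp). \tag{2}
$$

The *residual* of a state $U=(n,v)$ is $\mathfrak r=\partial_tU+D_UU-(0,E)$, so (1) says $\mathfrak r=0$. The potential vorticity $q=\operatorname{curl}v/n$ satisfies

$$
(\partial_t+v\cdot\nabla)q=(\omega_{\mathfrak r}-q\rho_{\mathfrak r})/n. \tag{3}
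$$

### 2.2. The vortex

Take closed intervals $I\Subset J\Subset J^+$ centred at $0$, and $\mathcal V\in C_c^\infty(\mathbb R)$ with these properties:

- On $J^+$, $\mathcal V(y)=\mathcal V(0)+y+b(y)>0$, where $b=0$ on $I$, $b''>0$ on $J^+\setminus I$, and $|b'|\le\frac12$.
- The sets $J^+\cup\overline{\{\mathcal V''>0\}}$ and $\overline{\{\mathcal V''<0\}}$ are disjoint.

To obtain $\mathcal V$, build $\mathcal V'$ from monotone pieces separated by plateaus. Rescaling to $c\mathcal V(\cdot/c)$, we may assume $\|\mathcal V'\|_{L^1}\le\varepsilon/100$.

For large $R$ put $y=r-R$ and $\Omega_*=R^{-1}(1+\mathcal V(0)/R)$. We identify intervals in $y$ with annuli.

**Lemma 2.** *Let $R$ be large, let $W$ range over a bounded subset of $C_c^\infty(I)$, and let $m$ be large. There is a steady radial solution $U_0=(n_0,v_0)$, $v_0=Ve_\theta$, with $V$ supported in $|y|\le C$ and*

$$
V+n_0-\Omega_*r=\beta:=b/R+m^{-2}W\quad\text{on }J. \tag{4}
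$$

*With all derivatives, $V=\mathcal V/R+O(R^{-2})$ and $(n_0-1,E_0)=O(R^{-3}e^{-|y|/2})$. On $J$ we have $q_0'\ge R^{-2}/4$. There is a radial $\chi\in C_c^\infty(\{r>0\})$, independent of $m$, such that $|\chi|\le1$, $\chi q_0'=|q_0'|$, and $q_0'=0$ on a fixed neighbourhood of $\operatorname{supp}\chi'$.*

*Proof.* Given a radial $n$, define $V[n]$ by gluing three functions. In the middle use $\Omega_*r-n+\beta$. On the left and right use

$$
\frac1{Rr}\int_{\mp\infty}^y(R+s)\,n(R+s)\,\mathcal V'(s)\,ds .
$$

Glue with a fixed partition of unity whose transitions lie in $J^+\setminus J$.

With $\zeta=(n^2-1)/2$, the steady equations are $E=\nabla\zeta-V^2e_r/r$ and $\operatorname{div}E=n-1$. Equivalently,

$$
\zeta=(1-\Delta)^{-1}\Big[1+\zeta-\sqrt{1+2\zeta}-\operatorname{div}\big(V[n]^2e_r/r\big)\Big].
$$

The kernel of $(1-\Delta)^{-1}$ and its gradient are integrable against $e^{r/2}$. Hence the right side is a contraction on the radial functions with $\|e^{|y|/2}\zeta\|_\infty\le CR^{-3}$. Elliptic regularity gives the derivative bounds. The solution depends continuously on $m^{-2}W$.

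Outside the transitions, $q_0=\mathcal V'/R$ exactly. On the transitions, $q_0'=b''/R+O(R^{-2})>0$. Between them,

$$
q_0'=b''/R+(1+b')/R^2+O(R^{-3}).
$$

The choice of $\mathcal V$ now gives $\chi$. ∎

Put $\Omega=V/r$ and $H_0=H_{U_0}=1+O(1/R)$.

**Lemma 3.** *For all fields $f,g$,*

$$
|\langle H_0f,B_gf\rangle|\le\big(\tfrac54+O(1/R)\big)\gamma(g)\|f\|^2+C\|g\|_\infty\|f\|\big(\|f\|+\|\omega_f\|\big).
$$

*Proof.* Integration by parts gives

$$
\langle f,B_gf\rangle=\int\tfrac12\rho_f^2\operatorname{div}v_g+v_f\cdot\big(\nabla v_g-\tfrac12\operatorname{div}v_g\big)v_f+\rho_fv_f\cdot\nabla\rho_g .
$$

The integrand is at most $(2^{-1/2}+\frac12)\gamma(g)|f|^2$ in absolute value. The contribution of $H_0-1$ is integrated by parts in the same way, using

$$
v_f\operatorname{div}v_f=\operatorname{div}(v_f\otimes v_f)-\tfrac12\nabla|v_f|^2-\omega_fv_f^\perp.\qquad∎
$$

### 2.3. Parameters

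Fix $R$ large. Then choose, in this order, a large $K\ge N+1$, a large $L$, and a large integer $m$. Put

$$
\alpha=m^{-K},\qquad\varsigma=\alpha^3,\qquad\delta=m^{-L}.
$$

All fields below are invariant under rotation by $2\pi/m$. We use three conventions.

- Constants in $\lesssim$ and $O(\cdot)$ do not depend on $m$. Constants in $O(R^{-k})$ do not depend on $R$ either.
- $f=\mathcal O(B)$ means $|\nabla^kf|\lesssim_kBm^k$ for all $k$.
- $X\preceq Y$ means $X\le m^CY$ for large $m$, with $C$ **independent of $L$**.

Once $L$ is large, a fixed positive power of $\delta$ therefore absorbs any loss hidden in $\preceq$. We use this finitely many times.

## 3. A travelling wave with a sonic horizon

Let $\vartheta=\theta-\Omega_*t$. Given a state $U_p=(n_p,v_p)$ and a function $\Theta(r)$, put

$$
x=\vartheta-\Theta(r),\qquad\xi=\frac{\nabla x}{|\nabla x|},\qquad Y=v_p-\Omega_*re_\theta+n_p\xi,\qquad\lambda=Y\cdot\nabla x .
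$$

Thus $Y$ is the velocity, in the rotating frame, of the sound ray with normal $\xi$.

**Proposition 4.** *There are a vortex $U_0$ as in Lemma 2, a neutral state $U_p$ stationary in the rotating frame, and a function $\Theta$ with the following properties.*

**(a)** *$U_p-U_0=\mathcal O(\alpha)$, $\Theta'=\mathcal O(\alpha)$, and the residual of $U_p$ is $\mathcal O(\delta^{10})$. All three are supported in $J$.*

**(b)** *For $|y|\le4/m$ we have $Y=0$ on $\{x=0\}$, and*

$$
-\partial_x\lambda=\kappa_0\big(\cos mx+O(m^{-1/2})\big),\qquad\kappa_0\approx\alpha m .
$$

**(c)** *$\gamma(U_p-U_0)\le0.55\,\kappa_0$, $\ \|q_p-q_0\|_{C^1}\lesssim\alpha$, and $|\nabla u_p|\lesssim\alpha m^{1/2}$.*

The proof occupies the rest of this section.

### 3.1. The mode equation

On $J$ put $\nu=\Omega_*-\Omega=(n_0-\beta)/r$. Consider a stationary linear perturbation with potential $\varphi$, and set $p=n_0\rho-\varphi$. Let $\rho,w,\varphi$ be proportional to $\cos l\vartheta$ and $u$ to $\sin l\vartheta$, where $l=jm$ and $j\ge1$. With sources $g_i$, the amplitudes satisfy

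$$
l\nu\rho+\frac{(rn_0u)'}r-\frac{ln_0w}r=g_1,\qquad-l\nu u-2\Omega w+p'=g_2,\qquad l\nu w+\omega_0u-\frac{lp}r=g_3 .
$$

Put $d=l^2\nu^2-2\Omega\omega_0$. Up to source terms,

$$
u=\frac ld\Big(\nu p'-\frac{2\Omega p}r\Big),\qquad w=\frac1d\Big(\frac{l^2\nu p}r-\omega_0p'\Big). \tag{5}
$$

Substituting in the first equation and adding Poisson's equation gives

$$
\begin{aligned}
-p''+c_1p'+c_0p+l^2c_2\beta p-dn_0^{-2}\varphi&=g,\\
-\varphi''-\varphi'/r+(l^2r^{-2}+n_0^{-1})\varphi&=-p/n_0 .
\end{aligned} \tag{6}
$$

Here $c_2=(2n_0-\beta)/(rn_0)^2>0$. The coefficients $c_0,c_1$ depend on $l$ only through $d'/d$, so as $m\to\infty$ they converge smoothly to limits independent of $j$ and $W$. The source $g$ is a combination of the $g_i,g_i'$ with coefficients $O(m)$.

We impose Dirichlet conditions on $p,\varphi$ at $\partial J$. The second equation gives $l^2\|\varphi\|\lesssim\|p\|$. It also shows that $l^2\varphi\rightharpoonup-r^2p/n_0$ whenever $p$ converges in $L^2$. This leads to the Sturm–Liouville operators

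$$
\mathcal H_j=-\partial_y^2+c_1\partial_y+c_0+n_0^{-1}+j^2c_2W
$$

on $I$, with Dirichlet conditions and with coefficients taken at $m=\infty$.

**Lemma 5.** *There is $W\in C_c^\infty(\operatorname{int}I)$, vanishing on a closed interval $I_0\Subset I$ around $0$, such that:*

- *the lowest eigenvalue of $\mathcal H_1$ is $0$, with an eigenfunction satisfying $p_*(0)=1$ and $\max p_*<1.05$;*
- *$\mathcal H_j$ is invertible for every $j\ge2$.*

*Proof.* Choose $p_*$ positive inside $I$ and zero at its ends, with the stated normalization. Arrange that $\mathcal H_0p_*$ vanishes near $0$ and near $\partial I$, but not identically. Then $W=-\mathcal H_0p_*/(c_2p_*)$ has the first property.

Fix a closed interval $I_1$ on which $W\ne0$. Consider the uniformly small smooth perturbations of $W$, supported in $I_1$, that keep the lowest eigenvalue of $\mathcal H_1$ equal to $0$. They form a Baire space, in which invertibility of $\mathcal H_j$ is an open condition.

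This condition is also dense. Suppose $\mathcal H_jp_j=0$ with $p_j\ne0$. The differentials of the two simple eigenvalues with respect to $W$ are $p_*^2$ and $j^2p_j^2$, times a common positive weight. They are linearly independent on $I_1$: otherwise $p_j$ would be a multiple of $p_*$ on an interval, forcing $(j^2-1)W=0$ there. So we can move the second eigenvalue while fixing the first. Baire's theorem finishes the proof. ∎

Fix a truncation order $k_*$. Take $0\le\chi_1\in C_c^\infty(\operatorname{int}I_1)$, not identically zero, and replace $W$ by $W+a\chi_1$. Here $|a|\le a_*$, with $a_*$ small depending on $k_*$. For $j=1$, add a term $\mu\chi_1$ to $g$, where $\mu\in\mathbb R$ is unknown, and prescribe $p(0)=c$. For $2\le j\le k_*$ put $\mu=c=0$.

The limit problems are injective. For $j=1$ and $a=0$ this follows by testing against $p_*$, and it persists for small $a$. We claim that, for large $m$ and uniformly in $a$,

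$$
\|p\|_{H^1}+m\|\sqrt b\,p\|+|\mu|\lesssim\|g\|+|c| . \tag{7}
$$

Multiplying (6) by $p$ gives (7) with the extra term $\|p\|+|\mu|$ on the right. If that term could not be removed, there would be a sequence with $m\to\infty$, $\|p\|+|\mu|=1$ and $g,c\to0$. A subsequence converges uniformly. Its limit vanishes off $I$, since $b>0$ there, and is a nonzero solution of a homogeneous limit problem. This contradiction proves (7). The Fredholm alternative gives unique solvability.

Differentiating (6) shows that each further derivative costs a factor $m$. So the solution operator loses only an absolute power of $m$ in the classes $\mathcal O(\cdot)$.

The solutions are also localized. Let $\chi_a,\chi_b$ be cutoffs supported in $\operatorname{int}J\setminus I$, with $\chi_b=1$ on $\operatorname{supp}\chi_a$. Testing (6) against $\chi_a^2p$ and $\chi_a^2\varphi$ gives

$$
\|\chi_a(p,\varphi)\|\lesssim m^{-1}\|\chi_b(p,\varphi,g)\| .
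$$

By iteration, if $g=\mathcal O(m^{-\infty})$ locally in $\operatorname{int}J\setminus I$, then the same holds for the solution.

### 3.2. The leading term

Let $f_1$ be the solution with $j=1$, $g=0$, $c=1$, and let $\mu_1$ be its multiplier. By the compactness argument above, $p$ and $\mu_1$ converge to the solution of the limit problem. Hence $\max|p|<1.05$ for large $m$. Testing the limit problem against its ground state shows that the limit of $\mu_1$ has the sign of $a$.

From (6) and (7), $\|p^{(k)}\|\lesssim m^{k-1}$ for $k\ge1$, and $\|\varphi^{(k)}\|\lesssim m^{k-2}$. By (5) and interpolation, the amplitudes of $f_1$ satisfy, uniformly on $J$,

$$
\rho=\frac p{n_0}+O(m^{-3/2}),\quad w=\frac p{r\nu}+O(m^{-3/2}),\quad u=O(m^{-1/2}),\quad(\rho,u,w)'=O(m^{1/2}). \tag{8}
$$

By the linearization of (3), the amplitude of the potential vorticity perturbation is $-q_0'u/(m\nu)$, plus an $O(m^{-2})$ smooth term due to $\mu_1$. That perturbation is therefore bounded in $C^1$.

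### 3.3. The expansion

We seek

$$
U_p=U_0+\sum_{k\le k_*}\alpha^kf_k,\qquad\Theta=\frac\pi{2m}+\sum_{k\le k_*}\alpha^k\Theta_k,
$$

with $\rho,w$ even and $u$ odd in $\vartheta$. The quadratic nonlinearity respects this parity. The condition $Y=0$ on $\vartheta=\Theta(r)$ reads

$$
u_p=r\Theta'(\Omega_*r-w_p),\qquad w_p+n_p(1+r^2\Theta'^2)^{-1/2}=\Omega_*r . \tag{9}
$$

We impose (9) on $I_0$, where it holds at order $\alpha^0$ because $\beta=0$. At order $\alpha^k$ it prescribes $u_k-rn_0\Theta_k'$ and $w_k+\rho_k$ at $\vartheta=\pi/2m$, in terms of products of earlier terms. For $k=1$ the second condition holds because $\cos(\pi/2)=0$, and the first defines $\Theta_1$.

For $k\ge2$ the source is $-\sum_{i<k}D_{f_i}f_{k-i}$. Its harmonics $1\le j\le k$ are solved by §3.1 with $c=0$. This produces a multiplier $\mu_k$.

For the radial part, parity leaves only the equation

$$
-2\Omega\bar w+(n_0\bar\rho)'-\bar E=\bar g_2,\qquad\bar\rho=(r\bar E)'/r . \tag{10}
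$$

The second condition in (9) prescribes $\bar w+\bar\rho$ on $I_0$. This turns (10) into a regular linear second-order ODE for $\bar E$ on $I_0$. Solve it, extend $\bar E$ smoothly with support in $I$, and define $\bar w$ on $J$ by (10), using $\Omega>0$. Then the first condition in (9) defines $\Theta_k$, normalized to vanish at $y=0$. Extend $\Theta_k$ with support in $I$.

We claim that $f_k$, $\Theta_k'$ and $\mu_k$ are $\mathcal O(m^{C_0(k-1)})$, with an absolute $C_0$. By induction, a product of $i\ge2$ earlier terms of total order $k$ is $\mathcal O(m^{C_0(k-i)+i})$. The steps above lose a fixed power $m^{C_1}$. So $C_0=C_1+2$ works. Take $K\ge C_0+4$.

The quantity $\sum\alpha^{k-1}\mu_k=\mu_1+o(1)$ is continuous in $a$ and changes sign on $[-a_*,a_*]$. Choose $a$ at which it vanishes. This removes the artificial source.

All the $f_k$ are $\mathcal O(m^{-\infty})$ locally in $\operatorname{int}J\setminus I$. Cut off their velocities and nonradial potentials there, and redefine their densities by Poisson's equation. The resulting state is neutral. For $k_*$ large, its residual and the defect in (9) are $\mathcal O(\delta^{11})$. Subtracting a cutoff of $Y|_{x=0}$ from the polar components of $v_p$ makes $Y|_{x=0}$ vanish exactly near $y=0$. This proves (a).

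Finally, (8) gives (b) and (c). In particular,

$$
\kappa_0=\frac{2\alpha m}R\big(1+O(1/R)\big),\qquad\gamma(U_p-U_0)\le\frac{1.05\,\alpha m}R\big(1+O(1/R)\big).\qquad∎
$$

## 4. The pulse

In this section we use coordinates $(t,x,y)$ and polar components. Fields are constructed near $x=0$ and extended $2\pi/m$-periodically.

Let $\kappa(y)=-\partial_x\lambda(0,y)$. Define $T$ and $T_1<T$ by

$$
\delta e^{\kappa_0T}=\delta^{1/(N+2)},\qquad e^{2\kappa_0(T_1-T)}=1-\varsigma .
$$

For $0\le t\le T_1$ put

$$
h=\delta e^{\kappa_0(T-t)},\quad\ell=\delta e^{\kappa(y)(T-t)},\quad s=\frac{\delta^2}{\ell^2},\quad A=\frac{\delta^2}h,\quad Z=A^2h^{1/2}.
$$

Then $A\le\delta\le h$, and $Z$ grows like $e^{3\kappa_0t/2}$. Since $\kappa_0T=O(\log m)$, we have $T\preceq1$. For $|y|\le4/m$ we also have $\ell/h\to1$ uniformly, and $1-s\in[\varsigma/2,2\varsigma]$ at $t=T_1$.

Choose a compactly supported function $F_0(X)$ with $|F_0'|\le1$, equal to $0$ for $X\ge0$ and to $\min(1,-X)$ on $[-2,0]$. By adding long, low bumps on the left, arrange that its first $N_1$ moments vanish, where $N_1$ is large depending on $N$. Let $F$ be the convolution of $F_0$ with a nonnegative mollifier supported in $[-\varsigma,\varsigma]$. Then $\operatorname{supp}F\subset[-L_0,\varsigma]$ for a constant $L_0$.

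Fix $0\le\chi_2\le1$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Let $\mathcal W$ solve Burgers' equation

$$
\mathcal W_s+\mathcal W\mathcal W_X=0,\qquad\mathcal W|_{s=0}=\chi_2(my)F(X).
$$

For $s\le1-\varsigma/2$ we have $|\mathcal W_X|\le(1-s)^{-1}$, and all derivatives of $\mathcal W$ are $\preceq1$. Put

$$
\Psi=\frac{\kappa\delta^2}{|\nabla x|\,\ell}\,\mathcal W\Big(s,\frac x\ell,y\Big),\qquad\mathbf e=(1,\xi),\qquad\mathcal N=\partial_t-\kappa x\partial_x-\kappa .
$$

Direct differentiation gives

$$
\mathcal N\Psi+2|\nabla x|\Psi\Psi_x=0 . \tag{11}
$$

**Proposition 6.** *There is a field $z$ on $[0,T_1]$, supported in $J$ and with $\int\rho_z=0$, such that $U_a=U_p+z$ and its residual $\mathfrak r$ satisfy the following.*

**(a)** *$|\partial_t^i\partial_y^j\partial_x^k(z-\Psi\mathbf e)|\preceq Ah^{1-k}$, and $z=0$ for $\varsigma\ell<x<1/m$, $|y|\le4/m$.*

**(b)** *$\|\mathfrak r\|_{H^k}+\|\omega_{\mathfrak r}\|_{H^k}\preceq Zh^{-k}$ for $k\le3$, and $\|E_{\mathfrak r}\|\preceq Z$. Both $\rho_{\mathfrak r}$ and $\omega_{\mathfrak r}$ are supported in $J$.*

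**(c)** *$\int_0^{T_1}\gamma(z)\,dt\le1+\log(1/\varsigma)$, $\ \|q_a-q_0\|_{C^1}\lesssim\alpha$, and $\|\nabla^k(U_a,q_a)\|_\infty\preceq h^{1-k}$ for $k\ge1$.*

*Proof.* Let $\mathcal C(B)$ be the class of functions supported in $\{-L_0\le x/\ell\le\varsigma,\ |y|\le2/m\}$ with $|\partial_t^i\partial_y^j\partial_x^kf|\preceq Bh^{-k}$. Multiplication by $x$ maps $\mathcal C(B)$ to $\mathcal C(hB)$. So does $\partial_x^{-1}$, on functions of zero $x$-mean. Each of these operations uses up one vanishing $x$-moment.

Let $\mathbb L$ be the linearization of $\partial_tU+D_UU$ at $U_p$. The coefficient of $\partial_x$ in $\mathbb L$ at $x=0$ is a symmetric matrix $M(y)$. Since $Y=0$ there, $M$ has eigenvectors $\mathbf e$, $(0,\xi^\perp)$, $(1,-\xi)$, with eigenvalues $0$, $-n_p|\nabla x|$, $-2n_p|\nabla x|$. For a scalar $\psi$, the definition of $B$ gives

$$
\mathbf e\cdot\mathbb L(\psi\mathbf e)=2\psi_t+2Y\cdot\nabla\psi+\big(\operatorname{div}Y+\xi\cdot(\xi\cdot\nabla)Y\big)\psi .
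$$

Because $Y$ vanishes along $\{x=0\}$, both terms in the bracket equal $-\kappa$ there. Hence, for $\psi\in\mathcal C(B)$,

$$
\mathbb L(\psi\mathbf e)=(\mathcal N\psi)\mathbf e+g+\mathcal C(hB),\qquad g\in\mathcal C(B),\quad g\perp\mathbf e . \tag{12}
$$

Here $g$ is a combination of $\psi$, $\psi_y$, $x\psi_x$ with coefficients depending only on $y$.

*Step 1: the linear part.* Define $\Psi_0$ like $\Psi$, with $\mathcal W$ frozen at $s=0$. Then $\mathcal N\Psi_0=0$. Start from $\Psi_0\mathbf e$ and Taylor expand the coefficients of $\mathbb L$ in $x$. An error in $\mathcal C(Ah^j)$ with vanishing moments is improved to $\mathcal C(Ah^{j+1})$ in two moves.

First remove its component $g_0\mathbf e$ by adding $\psi\mathbf e$, where $\psi=\ell^{-1}\int_t^{T_1}\ell g_0\,dt'$ and the integral is taken at fixed $x/\ell$ and $y$. Then $\mathcal N\psi=-g_0$, $\psi\in\mathcal C(Ah^j)$, and vanishing moments are preserved. Next remove the remaining component $g\perp\mathbf e$ by adding $-M^{-1}\partial_x^{-1}g$.

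The electric field only contributes at the next order. Indeed $\Delta=|\nabla x|^2\partial_x^2$ plus terms with at most one $\partial_x$. So for $\rho\in\mathcal C(B)$ with vanishing moments, $\Delta\varphi=\rho$ is solved by iteration, to any fixed order, with $\varphi\in\mathcal C(h^2B)$.

Stop at $j=2N+4$, where $h^j\le\delta^2\le A$. Redefine the density to be exactly $\Delta\varphi$. Only finitely many moments have been used. We obtain a field $\Psi_0\mathbf e+\mathcal C(Ah)$ that solves the linearized system, electric field included, up to $\mathcal C(A^2)$.

*Step 2: the nonlinear part.* Add $\Psi_1\mathbf e$, where $\Psi_1=\Psi-\Psi_0\in\mathcal C(A^2/h)$ has zero $x$-mean. We postpone the electric field of this and later corrections to Step 4. Any $z=\Psi\mathbf e+\mathcal C(Ah)$ satisfies

$$
D_zz=2|\nabla x|\Psi\Psi_x\mathbf e+\mathcal C(A^2).
$$

By (11) and (12), the error is now $g+\mathcal C(A^2)$, where $g\in\mathcal C(A^2/h)$ is orthogonal to $\mathbf e$ and has zero $x$-mean. Adding $-M^{-1}\partial_x^{-1}g$ leaves an error $g_*\in\mathcal C(A^2)$.

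*Step 3: the curl.* Add the velocity

$$
-\frac{\chi_2(mx)\,\xi^\perp}{n_p(0,y)|\nabla x|}\int_x^{1/m}v_{g_*}\cdot\xi^\perp\,dx' .
$$

It cancels the $\xi^\perp$-component of $g_*$. The remaining velocity component is a multiple of $\nabla x$. Its curl involves no $\partial_x$, so it lies in $\mathcal C(A^2)$. The $k$-th derivatives of all other new errors are $\preceq A^2h^{1-k}$ for $|x|\lesssim h$, and $\preceq A^2h$ elsewhere. Their $H^{k+1}$ norms are therefore $\preceq Zh^{-k}$.

*Step 4: the charge.* The total charge is $\preceq A^2h$, and so are its time derivatives. Remove it with a multiple of a fixed radial bump supported in $J\setminus I$.

The postponed electric field has zero curl. Its source is $\Psi_1=\operatorname{div}(re_\theta\,\partial_x^{-1}\Psi_1)$, plus a compactly supported function of zero mean and of $H^k$ norm $\preceq Zh^{-k}$. So its $H^k$ norm is also $\preceq Zh^{-k}$. Since $\rho_{\mathfrak r}$ has compact support and zero mean, $\|E_{\mathfrak r}\|\lesssim\|\rho_{\mathfrak r}\|$. This proves (a) and (b).

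For (c), put $s_0=\delta^2/h^2$. Then $\gamma(z)\le2\kappa_0s_0/(1-s_0)+m^CA$, which gives the integral bound. The curl of $\Psi\xi$ involves no $\partial_x$, so

$$
|\partial_t^i\partial_y^j\partial_x^k(q_a-q_p)|\preceq Ah^{-k}.
$$

Subtract the equations (3) for $q_a$ and $q_p$. The fluid crosses the level sets of $x$ with speed $\approx1$, so this equation also gives $|\partial_x(q_a-q_p)|\preceq A$. The remaining bounds follow from Proposition 4 and $A\le h$. ∎

## 5. Stability up to time $T_1$

Let $U=(n,v)$ solve (1) with data

$$
U(0)=U_a(0)-\big(\operatorname{div}[(1-\chi_2(r/m))E_0],\,0\big). \tag{13}
$$

The correction makes $n(0)-1$ compactly supported. It is $O(e^{-m/4})$ and does not change $q$.

**Proposition 7.** *The solution $U$ is smooth on $[0,T_1]$. There $f=U-U_a$ satisfies $\|E_f\|\preceq Z$ and $\|f\|_{H^k}\preceq Zh^{-k}$ for $k\le3$.*

The ordinary energy estimate is useless here, since it grows at the rate $\|\nabla U_0\|_\infty\gg\kappa_0$. We need an energy that the vortex conserves almost exactly.

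### 5.1. The linearization at the vortex

Put $\mathcal Lf=-B_{U_0}f+(0,E_f)$ and $Qf=(\omega_f-q_0\rho_f)/n_0$. Linearizing (3) gives

$$
Q\mathcal Lf=-\Omega\partial_\theta Qf-q_0'u_f . \tag{14}
$$

If $\partial_tf=\mathcal Lf$, then

$$
\frac d{dt}\big(\langle H_0f,f\rangle+\|E_f\|^2\big)=2\int r\Omega n_0^2\,u_f\,Qf, \tag{15}
$$

$$
\frac d{dt}\int\chi r\rho_fw_f=\int\chi rn_0^2\,u_f\,Qf+\int\chi'r\big(n_0u_fw_f-E_f^rE_f^\theta\big). \tag{16}
$$

To check these, write $E_f=\nabla\varphi$. For (15), pair the equation with $H_0f-(\varphi,0)$, and use (2) and the skew-symmetry of $\mathcal J$. For (16), use the following identity, valid modulo $\theta$-derivatives:

$$
\partial_t(r\rho_fw_f)=rn_0^2u_fQf-\operatorname{div}(rn_0w_fv_f-\varphi_\theta\nabla\varphi).
$$

Let $\mathcal A$ be a fixed closed annulus containing $\operatorname{supp}V\cup\operatorname{supp}\chi$ in its interior. We work with pseudodifferential operators on a larger annulus, acting on polar components, with symbols independent of $\theta$. The operator $\mathcal L$ is of this type. The sign $\equiv$ means equality modulo smoothing operators. All symbol bounds are uniform in $m$.

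**Lemma 8.** *There are operators $S$ (fields to scalars) and $\Lambda$ (scalars to fields), both of order $-1$, such that, with $\mathcal T\zeta=-\Omega\partial_\theta\zeta-q_0'u_{\Lambda\zeta}$,*

$$
Q\Lambda\equiv1,\qquad\mathcal L\Lambda\equiv\Lambda\mathcal T,\qquad(Q-q_0'S)\mathcal L\equiv\mathcal T(Q-q_0'S).
$$

*Proof.* At a unit covector $\eta$, the principal symbol of $\mathcal L$ has three distinct eigenvalues, with eigenvectors $(0,\eta^\perp)$ and $(1,\pm\eta)$. Diagonalize it. Off-diagonal terms of order $k$ are then removed successively, by conjugating with the identity plus an operator of order $k-1$, as in [18]. This gives $\Pi$ of order $0$ with $\Pi^2\equiv\Pi$ and $\Pi\mathcal L\equiv\mathcal L\Pi$. Its principal symbol is the orthogonal projection onto $(0,\eta^\perp)$.

The operator $Q$ is elliptic on that line. Hence there is $\Lambda\equiv\Pi\Lambda$ of order $-1$ with $Q\Lambda\equiv1$. Modulo smoothing, $\Pi-\Lambda Q\Pi$ is an idempotent of negative order, so $\Pi\equiv\Lambda Q\Pi$. With (14), this gives $\mathcal L\Lambda\equiv\Lambda\mathcal T$ and $Q\Pi\mathcal L\equiv\mathcal TQ\Pi$.

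It remains to show that $X=Q(1-\Pi)$ has the form $q_0'S$. The operator $\mathcal K=\mathcal L+\Omega\partial_\theta$ is elliptic on the other two eigenlines. So there is $\mathcal K^\sharp$ of order $-1$ with $(1-\Pi)\mathcal K\mathcal K^\sharp\equiv1-\Pi$. By (14),

$$
X\equiv X\mathcal K\mathcal K^\sharp\equiv q_0'S_0+[X,\Omega\partial_\theta]\mathcal K^\sharp,
$$

where $S_0$ has order $-1$. The map $X\mapsto[X,\Omega\partial_\theta]\mathcal K^\sharp$ lowers the order by one and commutes with left multiplication by $q_0'$. Iterate and sum asymptotically. ∎

We use these operators on the nonradial part of a field, whose angular frequencies are at least $m$. There, operators of order $-1$ have $L^2$ norm $O(1/m)$, and smoothing errors are $O(m^{-\infty})$ times $\|f\|+\|E_f\|$, or times $\|\zeta\|$ for a scalar.

On the radial part we instead define $\Lambda=0$ and $Sf=E_f^r/n_0$. The last two identities of Lemma 8 then hold exactly, because $S\mathcal Lf=-u_f$ for radial $f$.

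### 5.2. The $L^2$ estimate

We make the bootstrap assumption

$$
\|f\|^{1/3}\|f\|_{H^3}^{2/3}\le\delta^{1/4}. \tag{17}
$$

It implies $\|f\|_{W^{1,\infty}}\lesssim\delta^{1/4}$, and the same bound for both Helmholtz components of $f$. Put $G=U_a-U_0$. It is supported in $J$, and

$$
\|G\|_\infty+\|\omega_G\|_\infty\lesssim\alpha,\qquad\gamma(G)\le0.55\kappa_0+\gamma(z).
$$

Let $q_f=q-q_a$. Then

$$
\begin{aligned}
\partial_tf&=\mathcal Lf+F_1,&F_1&=-B_{G+f/2}f-\mathfrak r,\\
(\partial_t+v\cdot\nabla)q_f&=-q_0'u_f+F_2,\qquad&F_2&=-v_f\cdot\nabla(q_a-q_0)-(\omega_{\mathfrak r}-q_a\rho_{\mathfrak r})/n_a .
\end{aligned} \tag{18}
$$

Outside $J$ the radial velocity is $O(\delta^{1/4})$, so $q_f$ stays supported in $\mathcal A$. Define

$$
\tilde q=q_f-q_0'Sf,\qquad\tilde f=\Lambda\tilde q,\qquad\varpi=\frac{rn_0^2}{|q_0'|+\alpha^2},
$$

$$
\mathcal E^2=\langle H_0f,f\rangle+\|E_f\|^2+\int\chi\Omega\varpi q_f^2+\int\varpi\tilde q^2+2\int\chi r\rho_{\tilde f}w_{\tilde f}.
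$$

Both $\Omega$ and $\Omega\varpi q_0'^2$ are $O(R^{-2})$. Also $\|Sf\|\le2\|E_f\|+O(1/m)\|f\|$ and $\|\tilde f\|\lesssim\|\tilde q\|/m$. Hence

$$
\mathcal E^2=\big(1+O(1/R)\big)\Big(\|f\|^2+\|E_f\|^2+\int\varpi\tilde q^2\Big).
$$

From $\omega_f=q_a\rho_f+nq_f$ we get

$$
\|\sqrt\varpi\,q_f\|+\|\omega_f\|\lesssim\mathcal E,\qquad\|Qf-q_f\|\lesssim\alpha\mathcal E .
$$

By (2), $\|F_1\|_{H^{-1}}+\|E_{F_1}\|\lesssim\alpha\mathcal E+m^CZ$. Lemma 8 and (14) give, up to $O(m^{-\infty})\mathcal E$,

$$
(\partial_t+v\cdot\nabla)\tilde q=-q_0'u_{\tilde f}+F_3,
$$

$$
F_3=F_2-q_0'SF_1-(v-v_0)\cdot\nabla(q_0'Sf)-q_0'u_{\Lambda(Qf-q_f)} .
$$

The weight $\varpi$ is bounded on $J$, and $\varpi q_0'^2$ is bounded everywhere. Every term of $F_2,F_3$ that is neither supported in $J$ nor a multiple of $q_0'$ carries a factor $v_f=O(\delta^{1/4})$. Therefore

$$
\|\sqrt\varpi F_2\|+\|\sqrt\varpi F_3\|\lesssim\alpha\mathcal E+m^CZ .
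$$

By Lemma 8 again, $\partial_t\tilde f=\mathcal L\tilde f+F_4$ on $\mathcal A$, with $\|F_4\|\lesssim(\alpha+\gamma(G))\mathcal E+m^CZ$.

Now differentiate $\frac12\mathcal E^2$, using (15) and (16). There are three groups of terms.

*Terms due to the vortex.* Up to $O(\alpha\mathcal E^2)$, these are

$$
\int\Omega\,(rn_0^2-\varpi|q_0'|)\,u_fq_f+\int\chi\,(rn_0^2-\varpi|q_0'|)\,u_{\tilde f}\,\tilde q,
$$

together with the $\chi'$ term of (16) for $\tilde f$. The two integrals are $O(\alpha\mathcal E^2)$, since $rn_0^2-\varpi|q_0'|=\alpha^2\varpi\lesssim\alpha\sqrt\varpi$. Near $\operatorname{supp}\chi'$ we have $\varpi\approx\alpha^{-2}$, so $\tilde q=O_{L^2}(\alpha\mathcal E)$ there. By pseudolocality, the $\chi'$ term is $O(\alpha^2\mathcal E^2)$.

*Transport terms.* These are

$$
\tfrac12\int\operatorname{div}\big(\varpi(v-v_0)\big)\tilde q^2+\tfrac12\int\operatorname{div}\big(\chi\Omega\varpi(v-v_0)\big)q_f^2 .
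$$

They are at most $\big[(2^{-1/2}+O(1/R))\gamma(G)+C\alpha\big]\mathcal E^2$.

*Forcing terms.* Lemma 3 bounds $\langle H_0f,F_1\rangle$. The others are bounded above; note that $F_4$ is paired with $\tilde f=O_{L^2}(\mathcal E/m)$.

Altogether,

$$
\mathcal E'\le(2\gamma(G)+C\alpha)\mathcal E+m^CZ\le\big(\tfrac32\kappa_0+2\gamma(z)\big)\mathcal E+m^CZ,
$$

because $\alpha=o(\kappa_0)$. Since $Z$ grows at the rate $\frac32\kappa_0$, Gronwall's inequality and Proposition 6(c) give

$$
\|f\|+\|E_f\|\preceq Z . \tag{19}
$$

### 5.3. Derivatives of the vorticity

Put

$$
\Xi(t)=\sup_{[0,t]}\frac{h^3\|f\|_{H^3}}Z,\qquad\mathcal R=Zh^{-3}\big(1+\Xi^{2/3}+\delta^{1/4}\Xi\big).
$$

By (19) and interpolation, $h^{k-3}\|f\|_{H^k}\preceq\mathcal R$ for $k\le2$. Also $\|f\|_{W^{1,\infty}}\|f\|_{H^3}\lesssim\mathcal R$. Together with Proposition 6(c), these facts bound all lower-order and quadratic terms below by $m^C\mathcal R$.

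We first show that the flow of $v$ in $\mathcal A$ has gradient $\preceq1$. Let $\mathbf b=b^x\partial_x+b^y\partial_y$ be the velocity of $U_a$ in the rotating frame. Then

$$
|b^x|\approx1,\quad|\partial_yb^x|\lesssim1,\quad|b^y|+|\partial_yb^y|\lesssim\alpha m^{1/2}\lesssim T^{-1},\quad|\partial_t\mathbf b|+|[v_f,\mathbf b]|\preceq\delta^{1/4}.
$$

The last bound says that $\mathbf b$ almost solves the linearized flow equation. Write a solution of that equation as $\zeta_1\mathbf b+\zeta_2\partial_y$. Then

$$
|\dot\zeta_1|\lesssim|\zeta_2|+\delta^{1/5}|\zeta_1|,\qquad|\dot\zeta_2|\lesssim T^{-1}|\zeta_2|+\delta^{1/5}|\zeta_1| .
$$

So $|\zeta_1|/T+|\zeta_2|$ changes by a bounded factor on $[0,T_1]$, which proves the claim. The Jacobian of the flow is $\approx1$, since $n\approx1$.

Differentiate the second equation of (18) twice. The tensor $\nabla^2q_f$ is transported by the flow, with source $\nabla^2(F_2-q_0'u_f)-\nabla^2v\cdot\nabla q_f$. The formula $q_f=(\omega_f-q_a\rho_f)/n$ and the Gagliardo–Nirenberg inequality give

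$$
\|\nabla^2v\cdot\nabla q_f\|\preceq h^{-1}\|f\|_{H^2}+\|f\|_{W^{1,\infty}}\|f\|_{H^3}\preceq\mathcal R .
$$

The other source terms obey the same bound. As $\mathcal R$ is increasing and $T\preceq1$,

$$
\|q_f\|_{H^2}+\|\omega_f\|_{H^2}\preceq\mathcal R . \tag{20}
$$

### 5.4. The $H^3$ estimate

Let $g=(\rho_f,\nabla\Delta^{-1}\operatorname{div}v_f)$ and $f-g=(0,v_\circ)$. By (20), $\|v_\circ\|_{H^3}\preceq\mathcal R$.

Define $\mathcal M_Gg=B_Gg-(0,\omega_Gv_g^\perp)$ and $\mathcal M=\mathcal M_{U_0}$. On irrotational fields $\mathcal M_G=\mathcal JH_G$. Hence these operators preserve irrotationality, and $\mathcal M$ is skew on irrotational fields for $\langle H_0\cdot,\cdot\rangle$. Projecting the equation for $f$ gives

$$
\partial_tg+\mathcal Mg+\mathcal M_Gg+D_fg=O_{H^3}(m^C\mathcal R). \tag{21}
$$

No derivative is lost in the projection, because

$$
\operatorname{div}(v\cdot\nabla v_\circ)=\partial_iv^j\partial_jv_\circ^i,\qquad\operatorname{div}(\omega_av_g^\perp)=\nabla\omega_a\cdot v_g^\perp,
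$$

and the curl of the velocity part of $D_fg$ is bilinear in $\nabla f$ and $\nabla g$.

Put $\Phi^2=\langle H_0\mathcal M^3g,\mathcal M^3g\rangle$. Irrotational fields satisfy $\|\mathcal Jg\|=\|\nabla g\|$, so

$$
\Phi=\big(1+O(1/R)\big)\|\nabla^3g\|+O(\|g\|_{H^2}).
$$

The principal symbols of all the operators $D_{(\cdot)}$ commute. Hence $[\mathcal M^3,\mathcal M_G]$ and $[\mathcal M^3,D_f]$ have order three. By the tame product estimate and the integrations by parts of Lemma 3, the term $D_fg$ contributes $O(\delta^{1/4}\|f\|_{H^3}\Phi)$ to $(\Phi^2)'$.

Treat $\langle H_0\mathcal M^3g,\mathcal M^3\mathcal M_Gg\rangle$ in the same way. Up to

$$
O(\alpha\|\nabla^3g\|^2)+O(m^C\mathcal R\|g\|_{H^3}),
$$

it is the integral of a trilinear form in $(\nabla G,\nabla^3g,\nabla^3g)$ whose coefficients are universal polynomials in the undifferentiated $U_0$. Replacing $U_0$ by $(1,0)$ in this form costs $O(1/R)\gamma(G)\|\nabla^3g\|^2$.

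For $U_0=(1,0)$ the original expression equals $\langle\nabla^3g,\nabla^3\mathcal M_Gg\rangle$. Its top-order part is

$$
\langle\partial_{ijk}g,B_G\partial_{ijk}g\rangle+3\langle\partial_{ijk}g,D_{\partial_iG}\partial_{jk}g\rangle,
$$

which is at most $(\frac54+6)\gamma(G)\|\nabla^3g\|^2$ in absolute value. Therefore

$$
\tfrac12(\Phi^2)'\le(7.5\gamma(G)+C\alpha)\Phi^2+m^C\mathcal R(\Phi+\mathcal R).
$$

Now $7.5\cdot0.55<\frac92$, and $Zh^{-3}$ grows at the rate $\frac92\kappa_0$. Gronwall's inequality and Proposition 6(c) give $\Phi\preceq\mathcal R$. Thus $\Xi\preceq1+\Xi^{2/3}+\delta^{1/4}\Xi$, and so $\Xi\preceq1$.

The left side of (17) is then $\preceq Zh^{-2}\le\delta^{1/2}$. This closes the bootstrap and proves Proposition 7. ∎

## 6. Breakdown

Put $\tau=m\varsigma/\kappa_0\approx\alpha^2$. Suppose, for contradiction, that $U$ is smooth on $[T_1,T_1+\tau]$.

In this section $f=U-U_p$, and

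$$
\rho=n-n_p,\qquad\mathsf j=nv_f,\qquad\mathsf p=\tfrac13\rho^2(n+2n_p)\gtrsim\rho^2 .
$$

The residual of $U_p$ is $\mathcal O(\delta^{10})$. It is negligible in every estimate below, and we omit it from the formulas. We have

$$
\begin{aligned}
\partial_t\rho+\operatorname{div}(\rho v_p+\mathsf j)&=0,\\
\partial_t\mathsf j+\operatorname{div}(\mathsf j\otimes v_p+nv_f\otimes v_f)+\mathsf j\cdot\nabla v_p+\nabla(n_p^2\rho+\mathsf p)-\rho n_p\nabla n_p&=nE_f .
\end{aligned} \tag{22}
$$

### 6.1. A global $L^2$ bound

The relative energy identity for (22) is

$$
\frac d{dt}\frac12\int\big(n|v_f|^2+\mathsf p+|E_f|^2\big)=-\int\nabla v_p:\Big(nv_f\otimes v_f-E_f\otimes E_f+\big(\mathsf p+\tfrac12|E_f|^2\big)\mathrm{Id}\Big).
$$

At time $T_1$, $\Psi$ has size $O(\kappa_0\delta)$ on a set of area $O(\delta)$. By Propositions 6 and 7, $\|f-\Psi\mathbf e\|\preceq\delta^{5/2}$ at that time. Hence, throughout $[T_1,T_1+\tau]$,

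$$
\int\big(n|v_f|^2+\mathsf p+|E_f|^2\big)\lesssim\epsilon_0^2,\qquad\epsilon_0:=\kappa_0\delta^{3/2}. \tag{23}
$$

### 6.2. The region ahead of the pulse

Behind the front we know only (23), and the electric field acts at a distance. We show that the region ahead nevertheless stays quiet.

Let $c_*=\kappa_0\delta/m$, so that $c_*\tau=\varsigma\delta$. With $\bar t=t-T_1$, define

$$
\mathcal D(t,d)=\Big\{2\varsigma\delta+c_*\bar t+d<x<\tfrac1m-3\bar t-d,\quad|y|<\tfrac4m-3\bar t-d\Big\}.
$$

For $d\le2\delta$, the Sobolev and interpolation constants of these domains are $\preceq1$.

**Lemma 9.** *We have $|f|\preceq\delta^{6/5}$ on $\mathcal D(t,0)$ for $T_1\le t\le T_1+\tau$.*

*Proof.* Put

$$
M_1(t)=\|f\|_{H^1(\mathcal D(t,0))},\qquad M_3(t)=\sup_{0<d\le\delta}d\,\|f\|_{H^3(\mathcal D(t,d))}.
$$

Since $z(T_1)=0$ on $\mathcal D(T_1,0)$, Proposition 7 gives

$$
M_1(T_1)\preceq\delta^{3/2},\qquad\|f(T_1)\|_{H^3(\mathcal D(T_1,0))}\preceq\delta^{-1/2}.
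$$

Assume, as a bootstrap, that $M_1\le\delta^{3/2-1/20}$ and $M_3\le\delta^{1/2-1/20}$. We use the inequalities $\|\nabla f\|_\infty\preceq\|f\|_{H^1}^{1/2}\|f\|_{H^3}^{1/2}$ and $\|f\|_\infty\preceq\|f\|_{H^1}^{7/8}\|f\|_{H^3}^{1/8}$. For $d\le2\delta$ they give

$$
\|\nabla f\|_{L^\infty(\mathcal D(t,d))}\preceq\delta^{19/20}d^{-1/2},\qquad\|f\|_{L^\infty(\mathcal D(t,\delta))}\preceq\delta^{6/5}.
$$

Integrating the first bound in $d$ extends the second to $\mathcal D(t,0)$.

Fix $t$ and $d\le\delta$. For $t'\le t$ consider the domains $\mathcal D(t',d')$, where $d'=d+c_*(t-t')/2$. Their left side moves with speed $c_*/2$. The fastest characteristic speed across it is $\lambda+O(|f|)$. This is smaller than $c_*/2$, because $\lambda\le0$ there by Proposition 4(b). The other three sides also move inward faster than sound. So the boundary terms in the energy estimates for

$$
\partial_tf+D_Uf+D_fU_p=(0,E_f)
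$$

have the favourable sign. Moreover

$$
\int_{T_1}^t\|\nabla f\|_{L^\infty(\mathcal D(t',d'))}\,dt'\preceq\delta^{19/20}c_*^{-1/2}\preceq\delta^{9/20}.
$$

The usual commutator estimates therefore give, for $k=1,3$,

$$
\|f(t)\|_{H^k(\mathcal D(t,d))}\lesssim\|f(T_1)\|_{H^k(\mathcal D(T_1,0))}+\int_{T_1}^t\|E_f\|_{H^k(\mathcal D(t',d'))}\,dt' .
$$

By (23), $\|E_f\|_{H^1(\mathbb R^2)}\lesssim\epsilon_0$. Hence $M_1\preceq\delta^{3/2}$. Interior elliptic estimates on balls of radius $\approx d'$ give

$$
\|E_f\|_{H^3(\mathcal D(t',d'))}\lesssim\|\rho\|_{H^2(\mathcal D(t',d'/2))}+\frac{\epsilon_0}{d'^2}\lesssim\frac{M_3(t')}{d'}+\frac{\epsilon_0}{d'^2}.
$$

Since $d\int d'^{-2}\,dt'\le2/c_*$, we obtain

$$
\sup M_3\lesssim m^C\delta^{1/2}+\tau\sup M_3+\epsilon_0/c_* .
$$

Thus $M_3\preceq\delta^{1/2}$, and the bootstrap closes. ∎

### 6.3. A Riccati inequality

Let $\psi\ge0$ be a $C^1$ function supported in $[-6,4]$, with $\psi(X)=(X+6)_+^2$ for $X\le3$. Near $x=0$, and without periodizing, put

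$$
\phi=\psi\Big(\frac x{\varsigma\delta}\Big)\chi_2(2my),\qquad\mathcal I(t)=\int\phi\,(n_p\rho+\xi\cdot\mathsf j).
$$

The support $\Sigma$ of $\phi$ has area $|\Sigma|\approx\varsigma\delta/m$. By (23), $\int_\Sigma n\lesssim|\Sigma|$.

Consider time $T_1$ and $|my|\le1$. The characteristics of Burgers' equation show that $\mathcal W=1$ for $-\frac12\le X\le-3\varsigma$, and $\mathcal W\ge0$ to the right of this interval. Therefore

$$
\mathcal I(T_1)\ge\mathcal I_0,\qquad\mathcal I_0\approx\kappa_0\delta|\Sigma| .
$$

Differentiate $\mathcal I$ using (22). The linear terms containing $\phi_x$ add up to $\lambda\phi_x(n_p\rho+\xi\cdot\mathsf j)$. Since $\lambda$ vanishes at $x=0$, we have $|\lambda\phi_x|\lesssim\kappa_0$. Apart from $\phi_x$, all coefficients are $O(m)$. By (23),

$$
\mathcal I'=\int|\nabla x|\,\phi_x\big(\mathsf p+n(\xi\cdot v_f)^2\big)+O\big(m\epsilon_0|\Sigma|^{1/2}\big).
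$$

The part of $\Sigma$ where $x>3\varsigma\delta$ lies in $\mathcal D(t,0)$. By Lemma 9, it contributes $\preceq\delta^{11/5}$ to $\mathcal I$ and $\preceq\delta^{12/5}$ to the last integral.

Where $x\le3\varsigma\delta$, we have $\phi_x\ge0$ and $\phi^2\lesssim\varsigma\delta\,\phi_x$. So, as long as $\mathcal I\ge\mathcal I_0/2$, the Cauchy–Schwarz inequality gives

$$
\mathcal I'\ge\frac{c\,\mathcal I^2}{\varsigma\delta|\Sigma|}-C\kappa_0\delta^2(m\varsigma)^{1/2}-m^C\delta^{12/5}.
$$

The first term is $\gtrsim\kappa_0^2\delta^2/m$. The ratio of the second term to it is $O((m\alpha)^{1/2})$, and the third is negligible for large $L$. Thus $\mathcal I$ increases, and

$$
\mathcal I'\ge\frac{c\,\mathcal I^2}{2\varsigma\delta|\Sigma|}.
$$

It follows that $\mathcal I$ becomes infinite within a time

$$
\frac{2\varsigma\delta|\Sigma|}{c\,\mathcal I_0}\lesssim\frac\varsigma{\kappa_0}=\frac\tau m .
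$$

This is impossible for a smooth solution on $[T_1,T_1+\tau]$. Hence $T_1<T_*\le T_1+\tau$.

### 6.4. Proof of Theorem 1

It remains to measure the data (13). Take $v^\flat=Ve_\theta$ and $v^\sharp=v(0)-v^\flat$. By Lemma 2,

$$
\|\langle r\rangle^\sigma v^\flat\|_{H^N}=O(R^{\sigma-1/2}),\qquad\|\langle r\rangle^2\chi_2(r/m)E_0\|_{H^{N+1}}=O(R^{-1/2}),
$$

$$
\|\operatorname{curl}v^\flat\|_{L^1}=2\pi\|\mathcal V'\|_{L^1}+O(1/R).
$$

We fix $R$ so large that these three quantities sum to at most $\varepsilon/2$.

The field $U_a(0)-U_0$ is smooth and supported in the fixed annulus $J$. Its $H^N$ norm is at most

$$
C\alpha m^N+m^CA(0)h(0)^{-N}\le C\alpha m^N+m^C\delta,
$$

which tends to $0$ as $m\to\infty$. Its density has zero mean. By Bogovskii's formula on a fixed disc, that density equals $\operatorname{div}G_1$, with $G_1\in C_c^\infty$ tending to $0$ in $H^{N+1}$.

Put $G_0=\chi_2(r/m)E_0+G_1$. For large $m$ the data satisfy the bound in Theorem 1, and $T_*<\infty$ by §6.3. ∎
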